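\documentclass[12pt]{amsart}
\usepackage{amssymb}
\DeclareFontEncoding{OT2}{}{}
\newcommand{\Sha}{\mbox{\fontencoding{OT2}\fontfamily{wncyr}\fontseries{m}\fontshape{n}\selectfont Sh}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\EE}{\mathbb E}
\newcommand{\LL}{\mathcal L}
\newcommand{\KK}{\mathcal K}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\DD}{\mathcal D}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fd}{\mathfrak d}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\Nm}{\operatorname{N}}
\newcommand{\Sel}{\operatorname{Sel}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\ur}{\mathrm{ur}}
\newcommand{\eps}{\varepsilon}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
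\numberwithin{equation}{section}

\begin{document}

\title[Isogeny primes and Shafarevich-Tate groups]{Shafarevich-Tate Groups at the Sporadic Isogeny Primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\ell$ be one of the primes $11,17,19,37,43,67,163$. We prove that infinitely many elliptic curves over $\Q$ have an element of order $\ell$ in their Shafarevich-Tate group. With earlier work this gives the same conclusion for every prime which is the degree of a rational isogeny. The proof combines an $\ell$-isogeny descent with a $2$-descent in a thin family of quadratic twists carrying an explicit rational point. It assumes no conjecture on prime values of polynomials.
\end{abstract}

\maketitle

\section{Introduction}

Let $E/\Q$ be an elliptic curve. Its Shafarevich-Tate group $\Sha(E)$ classifies the torsors under $E$ which have points over every completion of $\Q$. Delaunay's heuristics \cite{Delaunay} predict that, for every prime $\ell$, infinitely many $E$ have $\Sha(E)[\ell]\neq0$. It is not even known that infinitely many primes occur as orders of elements of these groups; see \cite{BC} for a recent account.

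The prediction holds for $\ell=2,3,5,7,13$, and for these primes $\Sha(E)[\ell]$ can be arbitrarily large \cite{Bolling,CasselsVI,Fisher,Kloosterman,Matsuno}. They are the primes for which $X_0(\ell)$ has genus zero, so that one can vary a curve with an $\ell$-isogeny and give it many primes of bad reduction. For larger $\ell$ there are individual examples found by computation \cite{DS}, while the general constructions enlarge either the ground field or the dimension \cite{BKLS,FS,Kloosterman}.

By Mazur's theorem \cite{Mazur} exactly seven further primes are degrees of rational isogenies. Each occurs for only finitely many $j$-invariants, so the only freedom left is to twist. We show that this is enough.

\begin{Theorem}\label{Main}
Let $\ell\in\{11,17,19,37,43,67,163\}$. There is an elliptic curve $E/\Q$ with a rational $\ell$-isogeny such that, for infinitely many squarefree $d$, the quadratic twist $E^d$ has rank one and $\Sha(E^d)$ contains $(\Z/\ell\Z)^2$.
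\end{Theorem}

Let $\varphi:E\to E'$ be the isogeny and $\varphi'$ its dual. A rational point of $E^d$ which is not in the image of $\varphi'$ gives a nonzero element of the $\varphi'$-Selmer group. Under suitable local conditions on $d$, Cassels' formula \cite{CasselsVIII} then forces the $\varphi$-Selmer group to have dimension at least two. These classes survive in $\Sha(E^d)$ if the rank is one. Most of the paper is devoted to bounding the rank.

\begin{Theorem}\label{RankOne}
Let $f=X^3+c_1X+c_0\in\Z[X]$ be irreducible with discriminant $\Delta<0$, and let $E^d$ be the curve $dY^2=f(X)$. Let $\Sigma_0$ be a finite set of places containing $\infty$ and the primes dividing $2\Delta$. Suppose $E^{d_0}$ has root number $-1$. Let $p_0\notin\Sigma_0$ be a prime and $x_0$ an integer with $p_0\nmid f(x_0)$. Then there are infinitely many squarefree $d$ such that
\begin{enumerate}
\item $d/d_0$ is a square at every place of $\Sigma_0$;
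\item $E^d(\Q)$ has a point of infinite order with $X\equiv x_0\bmod p_0$;
\item $\Sel^{(2)}(E^d)\simeq\Z/2\Z$.
\end{enumerate}
\end{Theorem}

We comment on the relation to earlier work. Twists with an explicit point come from values of a binary cubic form times a linear form, as in Gouv\^ea and Mazur \cite{GM}. Shiga \cite{Shiga} has combined points on twists with visibility to produce elements of order $3$ in $\Sha$. Such families are too sparse for Smith's theorem \cite{Smith} that almost all twists have rank at most one. Twists of analytic rank one are known in families given by binary quadratic forms \cite{HS,WZ}. A direct $2$-descent in our family would call for simultaneous prime values of a cubic and a linear form. Prime values are known for the cubic form alone \cite{HBM}, and for linear forms together with one quadratic form \cite{AW,GS}, but to our knowledge not for this combination.

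We restrict instead to a subfamily in which the cubic form factors as a product of two norms. We know little about the prime factors of these norms, and we neutralize them using auxiliary primes. The $2$-Selmer group is then adjusted through the linear factor, which is controlled by Gowers norms. Additive combinatorics was combined with $2$-descent for curves with full rational $2$-torsion by Koymans and Pagano \cite{KP}. Our deepest inputs are the theorems of Kravitz, Kuca and Leng \cite{KKL} and of Leng \cite{Leng} recalled in Section~\ref{Gowers}. The method does not show that $\Sha[\ell]$ is unbounded, and it does not apply to primes which are not isogeny degrees.

\subsection{Organization}
Section~\ref{Aux} introduces the auxiliary primes. In Section~\ref{Pairs} we define the family of twists and carry out the $2$-descent under a nondegeneracy condition. Section~\ref{Nondeg} shows that this condition holds often enough. Section~\ref{Gowers} contains the estimates for the linear factor. We deduce Theorem~\ref{RankOne} in Section~\ref{Inert} and Theorem~\ref{Main} in Section~\ref{Isog}.

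\subsection{Notation}
Until Section~\ref{Isog} we keep the data of Theorem~\ref{RankOne}, and implied constants may depend on them. Put $E=E^1$. Let $K=\Q(\theta)$ with $f(\theta)=0$, let $\tilde K$ be its Galois closure and let $K_0=\Q(\sqrt\Delta)$. The Galois group of $\tilde K$ is $S_3$. Write $\chi_0$ for the Dirichlet character of $K_0$, and $\chi$ for a cubic character on the ideals of $K_0$ attached to $\tilde K/K_0$. Norms are denoted by $\Nm$ and the divisor function by $\tau$.

Fix a finite set of places $\Sigma$, containing $\Sigma_0$, $p_0$ and the primes below $20$, such that the ring of $\Sigma$-integers of $K$ is principal. A prime outside $\Sigma$ is {\em split}, {\em mixed} or {\em inert} according as its Frobenius in $S_3$ has order $1$, $2$ or $3$.

Let $N$ be a large parameter, $\LL=\log N$ and $n=\lceil10^4\log\LL\rceil$. Define
\begin{gather*}
\log Q=\LL^{0.01},\qquad \log L=\LL^{0.03},\qquad \log z_0=\LL^{0.04},\\
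\log z_1=\LL^{0.05},\qquad \log X_0=\LL^{0.09},\qquad \log D=\LL^{0.1},\qquad z=N^\eps,
\end{gather*}
where $\eps>0$ is a small absolute constant. An integer is {\em rough} if it has no prime factor $\le z_0$, and {\em smooth} if it has no prime factor $>z_0$. We apply these terms to ideals through their norms.

\section{Auxiliary Primes}\label{Aux}

\subsection{Local conditions}
We identify $H=\mathrm H^1(\Q,E[2])$ with the group of classes of square norm in $K^\times/K^{\times2}$, and write it additively. For $S\supset\Sigma$ let $H(S)$ be the subgroup of classes unramified outside $S$. By the choice of $\Sigma$, the ramification of a class at finitely many primes outside $\Sigma$ can be prescribed freely, and a class in $H(\Sigma)$ which is trivial at every place of $\Sigma$ is zero.

For a place $r$ put $H_r=\mathrm H^1(\Q_r,E[2])$, and let $\KK_r(d)\subset H_r$ be the image of $E^d(\Q_r)$. We use the following facts.
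\begin{itemize}
\item For $r\notin\Sigma$ the unramified subgroup $H_r^\ur$ has dimension $2$, $1$ or $0$ according as $r$ is split, mixed or inert, and $H_r$ has twice this dimension. The group $\KK_r(d)$ equals $H_r^\ur$ if $\ord_rd$ is even, and is a complement to it otherwise \cite[Section 2]{MR}.
\item There are quadratic forms on the $H_r$, refining the Tate pairings, whose sum vanishes on $H$ and for which every $\KK_r(d)$ is Lagrangian \cite[Section 4]{PR}, \cite[Section 5]{KMR}.
\end{itemize}

Call a split prime $q$ {\em auxiliary} if every class in $H(\Sigma)$ is trivial at $q$. Let $V_q\subset H(\Sigma\cup\{q\})$ be the group of classes trivial at every place of $\Sigma$.

\begin{Lemma}\label{Vq}
Localization identifies $V_q$ with a complement to $H_q^\ur$. This complement equals $\KK_q(d)$ for exactly one of the two classes $d\in\Q_q^\times/\Q_q^{\times2}$ of odd valuation. If $q'\ne q$ is also auxiliary, then $V_q$ is trivial at $q'$ if and only if $V_{q'}$ is trivial at $q$.
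\end{Lemma}

\begin{proof}
The map $V_q\to H_q/H_q^\ur$ is injective by the choice of $\Sigma$, and surjective by Poitou-Tate duality. Reciprocity shows that $V_q$ is Lagrangian in $H_q$. The Lagrangian complements to $H_q^\ur$ correspond to alternating $2\times2$ matrices over $\F_2$, so there are two. Multiplying $d$ by a nonsquare unit changes the image of a point of order $2$ by a nonzero unramified class. Hence the two groups $\KK_q(d)$ are distinct. The last assertion holds because $\langle\xi,\xi'\rangle_q=\langle\xi,\xi'\rangle_{q'}$ for $\xi\in V_q$ and $\xi'\in V_{q'}$.
\end{proof}

For $\xi\in H$ let $[\xi]_q$ be its image in $H_q/V_q$. If $\xi$ is unramified at $q$, then $[\xi]_q=0$ exactly when $\xi$ is trivial at $q$.

\subsection{Auxiliary systems}
Following Linnik, we use a zero density estimate in place of the Riemann hypothesis. Call a nontrivial quadratic Hecke character of $\tilde K$ {\em $(T,\eta)$-bad} if its conductor has norm at most $T$ and its $L$-function has a zero with $\Re s>1-\eta$ and $|\Im s|\le T$. By the log-free estimate of \cite{TZ} there are $\ll T^{O(\eta)}$ such characters. So we can fix $c>0$ such that $O(Q^{1/4})$ characters are $(Q^{20n},c/n)$-bad and $O(z^{1/4})$ are $(N^{60},c)$-bad.

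A prime in $(Q,2Q]$ is {\em exceptional} if a character of the first kind ramifies above it. A prime greater than $z$ is {\em exceptional} if one of the second kind does. There are $O(Q^{1/3})$ and $O(z^{1/3})$ of these primes, respectively.

\begin{Lemma}\label{Cheb}
Let $S_1$ consist of at most $2n$ nonexceptional primes in $(Q,2Q]$, and let $S_2$ consist of nonexceptional primes greater than $z$ with product at most $N^8$. Let $Y$ be a group with $H(\Sigma)\subset Y\subset H(\Sigma\cup S_1\cup S_2)$. The number of nonexceptional split primes in $(Q,2Q]$ at which $Y$ is trivial is
\[(1+O(\LL^{-1}))\,\frac{\pi(2Q)-\pi(Q)}{6\cdot4^{\dim Y}}\,.\]
\end{Lemma}

\begin{proof}
The $S_3$-module $E[2]$ is absolutely irreducible and $\mathrm H^1(S_3,E[2])=0$. So $Y$ cuts out an extension of $\tilde K$ with group $\operatorname{Hom}(Y,E[2])$, of order $4^{\dim Y}=\LL^{O(1)}$. We must count the primes which split completely in it. Let $\psi$ be a nontrivial character of this group. If $\psi$ ramifies above $S_2$, it is not $(N^{60},c)$-bad. If it ramifies above $S_1$ but not $S_2$, it is not $(Q^{20n},c/n)$-bad. In both cases the conductor is within the stated bound, and the explicit formula bounds the sum of $\psi$ over primes with norm in $(Q,2Q]$ by $O(Q^{1-c/n}\LL^2)$. The remaining $\psi$ lie in a fixed finite set, and the prime ideal theorem applies to them. All these sums are $O_A(Q\LL^{-A})$ for every $A$, so the lemma follows by orthogonality.
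\end{proof}

\begin{Definition}
An {\em auxiliary system} is a tuple $(\fq_1,\dots,\fq_n,\fq'_1,\dots,\fq'_n)$ of primes of $K$ lying above distinct nonexceptional auxiliary primes $q_i,q'_i\in(Q,2Q]$, such that $V_q$ is trivial at $q'$ for any two distinct $q,q'$ among these. We write $\cQ$ for the set of these $2n$ rational primes, $m=\prod q_i$ and $m'=\prod q_i'$.
\end{Definition}

We choose an auxiliary system uniformly at random. By Lemma~\ref{Vq} the defining condition is symmetric. By Lemma~\ref{Cheb}, the number of ways to add one rational prime to a partial system depends only on its size, up to a factor $1+O(\LL^{-1})$. Hence, given some of the rational primes, the law of the others is at most twice the law obtained by choosing them uniformly one at a time. Note that
\begin{equation}\label{symbolzero}
H(\Sigma\cup\cQ)=H(\Sigma)\oplus\bigoplus_{q\in\cQ}V_q\quad\text{is killed by $[\,\cdot\,]_q$ for all $q\in\cQ$.}
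\end{equation}

\section{The Descent}\label{Pairs}

\subsection{Incident pairs}
An {\em incident pair} consists of elements
\[\alpha=\theta^2+a\theta+b,\qquad\beta=\theta^2+x\theta+y\]
of $\Z[\theta]$ with $b+y+ax=c_1$. Put $\lambda=x-a$. Multiplying out gives $\alpha\beta=u+v\theta$, where $u\in\Z$ and
\begin{equation}\label{defv}
v=\lambda b-a^2x-c_1x-c_0\,.
\end{equation}
If $v\ne0$, put $d=-v\Nm(\alpha)\Nm(\beta)$. Then $P=(-u/v,1/v^2)$ lies on $E^d$. Its class in $H$ is represented by $d(-u/v-\theta)$, and so equals $\sigma(\alpha)+\sigma(\beta)$, where $\sigma(\gamma)$ denotes the class of $\gamma\Nm(\gamma)$.

\begin{Lemma}\label{Wclass}
There are an integer $W$, composed of primes in $\Sigma$, and a class of $(a,\lambda,b)$ modulo $W$ on which the following hold. For each prime $r\in\Sigma$ the numbers $v$ and $d$ are nonzero, and their valuations and square classes in $\Q_r$ are constant. For each prime $r\in\Sigma_0$ the ratio $d/d_0$ is a square in $\Q_r$. Finally $-u/v\equiv x_0\bmod p_0$.
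\end{Lemma}

\begin{proof}
For $r\neq p_0$ take a small $r$-adic neighbourhood of $(a,\lambda,b)=(0,1,c_0+c_1+t)$. Here $v=t$, and $\Nm(\alpha)\Nm(\beta)\ne0$ at $t=0$. So a suitable small $t\ne0$ gives $d$ any square class. For $r=p_0$ take a neighbourhood of the pair $\alpha=\theta^2+x_0\theta+x_0^2+c_1$, $\beta=(\theta-x_0)^2$, whose product is $-f(x_0)(\theta-x_0)$.
\end{proof}

Given the auxiliary system, we choose an incident pair uniformly at random subject to this congruence, to $\fq_i\mid\alpha$ and $\fq_i'\mid\beta$ for all $i$, and to
\[1\le a\le N^{1/3},\qquad L<\lambda\le2L,\qquad 10N/L<\operatorname{sign}(d_0)\,b\le20N/L\,.\]
Probabilities and expectations refer to the joint choice of system and pair. We have $N\le|v|\le50N$ and $|\Nm(\alpha)|,|\Nm(\beta)|\le N^4$. Both $v$ and $d$ have the sign of $d_0$. Write $|v|=v_0w$, with $v_0$ composed of primes in $\Sigma$ and $w$ prime to $\Sigma$. Then $v_0$ and $\chi_0(w)$ are constant.

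Put $m_0=Wmm'$. For fixed $a$ and $\lambda$, the variable $b$ runs over a class modulo $m_0$, and $v$ over a progression of difference $m_0\lambda$. So an integer $e\le N^{1/2}$ divides $v$ with conditional probability $O(\gcd(e,m_0\lambda)/e)$. Combining this with the standard inequality $\tau(v)^C\ll\sum_{e\mid v,\,e\le N^{1/2}}\tau(e)^{O_C(1)}$ and with $\tau(m_0)=\LL^{O(1)}$ gives
\begin{equation}\label{moments}
\EE\,\tau(v)^C\ll\LL^{O_C(1)}\,.
\end{equation}

\subsection{Bounding the Selmer group}
Let $\Pi(\alpha)$ be the set of primes greater than $z$ which divide $\Nm(\alpha)$, and put $X(\alpha)=H(\Sigma\cup\Pi(\alpha))/H(\Sigma)$. This group has bounded order, and $[\,\cdot\,]_q$ is defined on it for $q\in\cQ$. Call $\alpha$ {\em clean} if each prime factor of $\Nm(\alpha)$ outside $\Sigma$ either divides $m$ or is a nonexceptional prime greater than $z$. Make the same definitions for $\beta$, with $m'$ in place of $m$.

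For clean $\alpha$ we regard $\sigma(\alpha)$ as an element of $X(\alpha)$ by removing its ramification at $\cQ$. By (\ref{symbolzero}) this does not change its symbols. Put
\[J=\{q\in\cQ\,:\,\KK_q(d)=V_q\}\,.\]
If $\alpha$ and $\beta$ are clean, the existence of $P$ shows that $(\sigma(\alpha),\sigma(\beta))$ lies in the kernel of
\begin{equation}\label{symbolmap}
X(\alpha)\oplus X(\beta)\longrightarrow\bigoplus_{q\in J}H_q/V_q\,,\qquad(\xi,\xi')\longmapsto([\xi]_q+[\xi']_q)_q\,.
\end{equation}

\begin{Definition}
The pair is {\em nondegenerate} if $\alpha$ and $\beta$ are clean and $(\sigma(\alpha),\sigma(\beta))$ generates the kernel of (\ref{symbolmap}). Its {\em residual group} $B$ consists of the classes in $H(\Sigma\cup\cQ)$ which lie in $\KK_r(d)$ for all $r\in\Sigma\cup\cQ$ and are trivial at every prime greater than $z$ dividing $\Nm(\alpha)$ or $\Nm(\beta)$ to odd order.
\end{Definition}

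\begin{Proposition}\label{Descent}
Suppose the pair is nondegenerate and $\Pi(\alpha)\cap\Pi(\beta)=\emptyset$. Suppose $w=tp$, where $p$ is an inert prime and $t$ is a product of at most $1+\dim B$ distinct mixed primes $\le z$. If no nonzero element of $B$ is trivial at all primes dividing $t$, then $\dim\Sel^{(2)}(E^d)\le2$.
\end{Proposition}

\begin{proof}
Let $T$ be the set of primes dividing $t$. They do not divide $\Nm(\alpha)\Nm(\beta)$. Let $S\subset H$ be the group of classes which are unramified at $T$ and lie in $\KK_r(d)$ for all $r\notin T$. It contains $B$ and the class $\xi_P$ of $P$.

Let $\xi\in S$. Since $H_p=0$, it is unramified outside $\Sigma\cup\cQ\cup\Pi(\alpha)\cup\Pi(\beta)$. Modulo $H(\Sigma\cup\cQ)$ it therefore defines an element of $X(\alpha)\oplus X(\beta)$, and this lies in the kernel of (\ref{symbolmap}). So $\xi$ or $\xi+\xi_P$ lies in $H(\Sigma\cup\cQ)$. An unramified element of $\KK_r(d)$ is trivial when $r\notin\Sigma$ and $\ord_rd$ is odd. It follows that $S=B+\langle\xi_P\rangle$.

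We finish by the method of Mazur and Rubin \cite{MR}. Choose $T_0\subset T$ such that $B\to\bigoplus_{r\in T_0}H_r^\ur$ is an isomorphism. Then $\#(T\setminus T_0)\le1$, so the Selmer classes which are unramified at $T\setminus T_0$ form a subgroup of index at most $2$. Pairing such a class with the elements of $B$ and using reciprocity shows that it is also unramified at $T_0$. It thus lies in $S$ and is trivial at $T$. As $\xi_P$ is trivial at $T$, the class is $0$ or $\xi_P$.
\end{proof}

\section{Nondegenerate Pairs}\label{Nondeg}

In this section we prove the following proposition.

\begin{Proposition}\label{Many}
With probability $\gg\LL^{-9}$ the pair is nondegenerate and $w$ is rough.
\end{Proposition}

We first note that
\begin{equation}\label{coprime}
\Pi(\alpha)\cap\Pi(\beta)\ne\emptyset\quad\text{with probability }O(1/z)\,.
\end{equation}
Indeed, for fixed $a$ and $x$ the two norms are cubics in $b$ with leading coefficients $\pm1$. They have no common root, because $1,\theta,\theta^2$ are linearly independent and distinct roots of $f$ generate distinct fields. Their resultant is a nonzero integer of size $N^{O(1)}$. It has $O(1)$ prime factors greater than $z$, and each divides $\Nm(\alpha)$ with probability $O(1/z)$.

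Next we record a local computation. Let $q\mid m$ and label the roots $\theta_1,\theta_2,\theta_3\in\Z_q$ of $f$ so that the chosen prime $\fq$ corresponds to $\theta_1$. Write $\gamma_1,\gamma_2,\gamma_3$ for the corresponding images of $\gamma\in K$. We have
\begin{equation}\label{alpha1}
\alpha_1=\theta_1^2+c_1-y+a(\theta_1-x)\,.
\end{equation}
So, given $\beta$ with $x\not\equiv\theta_1\bmod q$, the condition $\fq\mid\alpha$ determines $a$ modulo $q$, and the lifts of $a$ modulo $q^2$ correspond bijectively to the values of $\alpha_1/q$ modulo $q$. Suppose $\ord_q\Nm(\alpha)=1$ and $q\nmid\Nm(\beta)$. Then $\alpha_j\beta_j\equiv v(\theta_j-\theta_1)\bmod q$ for $j=2,3$. Hence
\begin{equation}\label{local}
\beta_2/\beta_3\bmod q\ \text{ depends only on $\alpha$,}\qquad d\in(\theta_1-\theta_3)\alpha_1\alpha_2\beta_1\beta_2\,\Q_q^{\times2}\,.
\end{equation}

\begin{Lemma}\label{Matched}
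Choose $\xi(\alpha)\in X(\alpha)$ for every $\alpha$ and $\xi(\beta)\in X(\beta)$ for every $\beta$, independently of the auxiliary system. Call a pair {\em matched} if $\alpha$ and $\beta$ are clean, $\xi(\beta)\notin\{0,\sigma(\beta)\}$, and $[\xi(\alpha)]_q=[\xi(\beta)]_q$ for all $q\in J$ dividing $m$. The probability $\delta$ that the pair is matched is $O(\LL^{-17})$.
\end{Lemma}

\begin{proof}
We discard events of probability $O(Q^{-1/2})$, and make errors of this size in total variation, without further mention.

{\em Step 1: paths.} By (\ref{alpha1}) we may regard $\beta$ as uniform on a set which depends only on the $\fq_i'$, and $\lambda$, given $\beta$, as uniform on a class modulo $Wm$ in $(L,2L]$. Let $L_1\asymp L^{1/2}$ be a multiple of $Wm'$, and cut $\Z$ into blocks of length $L_1$. In the same way, given $\alpha$ and the block containing $x$, we may regard $x$ as uniform on a class modulo $Wm'$ in that block.

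Starting from $(\alpha,\beta)$, choose new primes $\tilde\fq_i$ above the $q_i$, uniformly and independently. For the resulting system choose $\tilde\alpha$ according to its conditional law given $\beta$. Then resample $x$ within its block, once keeping $\alpha$ fixed and once keeping $\tilde\alpha$ fixed. This gives a path
\[\beta^-,\ \alpha,\ \beta,\ \tilde\alpha,\ \beta^+\]
whose consecutive terms are incident. For a given system, call a pair {\em rich} if it is matched and resampling $x$ gives a matched pair with probability at least $\delta/2$. A pair is rich with probability at least $\delta/2$. Given $\beta$, the $\fq'_i$ and the $q_i$, the two middle pairs of the path are independent and identically distributed. By Cauchy-Schwarz both are rich with probability at least $\delta^2/4$. So all four pairs are matched with probability at least $\delta^4/16$.

{\em Step 2: the endpoints.} Write $x^-=x+j$ and $x^+=x+\tilde\jmath$. Then
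\[x^+=x^-+h,\qquad y^+=y^--x^-h+g,\]
where $h=\tilde\jmath-j$ and $g=jh-\lambda j+\tilde\lambda\tilde\jmath$. The argument for (\ref{coprime}) lets us assume that $\Pi(\beta^-)\cap\Pi(\beta^+)=\emptyset$. Put $R=(48/47)^{n/3}$. Outside an event of probability $O(1/R)$ we have $|\tilde\jmath|\ge L_1/R$ and $\gcd(j,\tilde\jmath)\le Wm'R$.

For $q\mid m$, the {\em local path} at $q$ is $(x,y,a,\tilde a,j,\tilde\jmath)$ modulo $q^2$. Call it {\em admissible} if $q\nmid f(x)f(x^-)f(x^+)$ and if, in the case $\fq\ne\tilde\fq$, we also have
\[q\nmid(a-\tilde a)\Nm(\beta\beta^-\beta^+),\qquad\ord_q\Nm(\alpha)=\ord_q\Nm(\tilde\alpha)=1\,.\]
This fails with probability $O(1/q)$, so we assume that all local paths are admissible. There are at most $q^{10}$ admissible local paths at $q$, and any admissible choice for all $q\mid m$ has probability $O(m^{-10})$.

Fix such a choice. Up to a bounded factor, the law of $(\beta^-,j,\tilde\jmath,\lambda,\tilde\lambda)$ is dominated by the uniform law on a box, with $|j|,|\tilde\jmath|\le L_1$, subject to the congruence conditions. Here $j$ and $\tilde\jmath$ are multiples of $Wm'$, while $\lambda$ and $\tilde\lambda$ run over classes modulo $Wm^2$. Given $j$ and $\tilde\jmath$ as above, counting the solutions of a linear equation shows that $g$ takes each value with probability $O(m^2m'R^2/LL_1)$. Moreover $g$ is a multiple of $Wm'$, its class modulo $m^2$ is prescribed, and $|g|\le6LL_1$.

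Let $\Omega$ be the set of $(\beta^-,\beta^+)$ such that $\beta^-$ lies in a slightly enlarged box and satisfies the congruences modulo $Wm'$, and $h,g$ are multiples of $Wm'$ with $|h|\le2L_1$ and $|g|\le6LL_1$. This set depends only on the $\fq_i'$, and it is equidistributed modulo $m^2$. We have shown that, given the local paths, the law of the endpoints is at most $O(R^2)$ times the uniform law on the corresponding class modulo $m^2$ in $\Omega$.

{\em Step 3: local densities.} Given endpoints, let $q^2\rho_q$ be the number of admissible local paths at $q$ having these endpoints, with one modification. If $\fq\ne\tilde\fq$ and $[\xi(\beta^-)]_q\ne[\xi(\beta^+)]_q$, we omit the local paths for which $q\in J$ for all four pairs. These cannot occur in a matched path. There are $q^8$ possible endpoints modulo $q^2$, so $\rho_q$ has mean at most $1$ when $\fq=\tilde\fq$. Steps 1 and 2 give
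\begin{equation}\label{pathbound}
\delta^4\ll\frac1R+R^2\,\EE\,\frac1{\#\Omega}\sideset{}{'}\sum_{\Omega}\ \prod_{q\mid m}\rho_q\,.
\end{equation}
The sum is over clean endpoints with $\Pi(\beta^-)\cap\Pi(\beta^+)=\emptyset$ and $\xi(\beta^-)\notin\{0,\sigma(\beta^-)\}$.

Suppose $\fq\ne\tilde\fq$, and let them correspond to $\theta_1$ and $\theta_2$. By (\ref{alpha1}) the endpoints determine $\alpha$ and $\tilde\alpha$, and hence $\beta$, modulo $q$. The whole local path is determined by the further choice of $\alpha_1/q$ and $\tilde\alpha_2/q$ in $\F_q^\times$. So $\rho_q\le1$. Put $\sigma^*=\sigma(\beta^-)+\sigma(\beta^+)$ and $\xi^*=\xi(\beta^-)+\xi(\beta^+)$. We claim that
\begin{equation}\label{gain}
\rho_q\le3/4\quad\text{if $\sigma^*$ is trivial at $q$ and $\xi^*$ is not.}
\end{equation}
By (\ref{local}) we have $\beta_2/\beta_3\equiv\beta^-_2/\beta^-_3$ and $\beta_1/\beta_3\equiv\beta^+_1/\beta^+_3$. If $\sigma^*$ is trivial at $q$, it follows that $\sigma(\beta^-)$, $\sigma(\beta)$ and $\sigma(\beta^+)$ all agree at $q$. By (\ref{local}) again, the two pairs containing $\alpha$ give the same square class of $d$. By Lemma~\ref{Vq}, both have $q\in J$ for exactly half of the values of $\alpha_1/q$. The same holds for $\tilde\alpha$. Thus a quarter of the local paths are omitted, which proves (\ref{gain}).

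{\em Step 4: averaging.} Let $I$ be the set of $i$ with $\fq_i\ne\tilde\fq_i$. Fix $I$, the endpoints, the $\fq'_i$, and the $\fq_i$ with $i\notin I$. Choose the $q_i$ with $i\in I$ one at a time. Considering ramification at $\Pi(\beta^-)$, we see that $\xi^*$ is not in the group generated by $\sigma^*$, $H(\Sigma)$ and the $V_q$ already chosen. By Lemma~\ref{Cheb}, each new prime therefore satisfies the condition in (\ref{gain}) with probability at least $3/16-o(1)$. So the mean of $\prod_{i\in I}\rho_{q_i}$ is $O((31/32)^{\#I})$. The product of the other $\rho_{q_i}$ has mean $O(1)$ on $\Omega$. Each index lies in $I$ with probability $2/3$, independently. Hence (\ref{pathbound}) gives
\[\delta^4\ll R^{-1}+R^2(47/48)^n\ll(47/48)^{n/3}\ll\LL^{-68}\,.\qedhere\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{Many}]
Fix the system and $\lambda$. For a prime $r\notin\Sigma\cup\cQ$, each of $\Nm(\alpha)$, $\Nm(\beta)$ and $v$ vanishes for a proportion at most $3/r$ of the $(a,b)$ modulo $r$. Sift the two norms by these primes up to $z$, and $v$ by those up to $z_0$. For small enough $\eps$ the fundamental lemma of the sieve \cite[Chapter 6]{FI} leaves a proportion $\gg\LL^{-9}$. The probability that a prime of $\cQ$ divides $v$ or the wrong norm is $O(n/Q)$. The probability that an exceptional prime greater than $z$ divides one of the norms is $O(z^{-1/2})$. So with probability $\gg\LL^{-9}$ both $\alpha$ and $\beta$ are clean and $w$ is rough.

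Suppose such a pair is degenerate, and let $(\xi,\xi')$ lie in the kernel of (\ref{symbolmap}) but not in the span of $(\sigma(\alpha),\sigma(\beta))$. The groups $X(\alpha)$ and $X(\beta)$ have bounded order. So the case $\xi'\notin\{0,\sigma(\beta)\}$ is covered by $O(1)$ applications of Lemma~\ref{Matched}. The case $\xi\notin\{0,\sigma(\alpha)\}$ is the same with the roles of $\alpha$ and $\beta$ exchanged.

In the remaining case $(0,\sigma(\beta))$ lies in the kernel. For $q\mid m$, the class $\sigma(\beta)$ is unramified and nontrivial at $q$ with probability $3/4+O(1/q)$. Given this, $q\in J$ with probability $1/2+O(1/q)$, by (\ref{alpha1}) and (\ref{local}). By the Chinese remainder theorem this case has probability $O((5/8)^n)$. All three cases have probability $o(\LL^{-9})$.
\end{proof}

\section{Gowers Norms}\label{Gowers}

For a function $G$ on $\Z$ supported on an interval of length $O(U)$, and for integers $k\ge2$ and $1\le M\le U$, put
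\[\|G\|_{k,M,U}^{2^k}=\frac{M^k}{U^{k+1}}\sum_{s\in\Z}\ \sum_{h\in\Z^k}\ \prod_{\omega\in\{0,1\}^k}\mathcal C^{|\omega|}G(s+M\omega\cdot h)\,,\]
where $\mathcal C$ is complex conjugation. This is the mean, over the classes modulo $M$, of the $2^k$-th powers of the Gowers norms of the restrictions of $G$.

\begin{Theorem}\label{Inputs}
Let $0<\delta<1/2$.
\begin{enumerate}
\item For all $k$ and $A$ we have $\|\mu1_{[1,U]}\|_{k,1,U}\ll_{k,A}(\log U)^{-A}$.
\item For each $r\ge2$ there are $k$ and $C$ with the following property. Let $P_1,\dots,P_r\in\Z[s]$ have degree at most $3$ and coefficients bounded by $R$. Suppose their coefficients $e_i$ of $s^3$ differ pairwise by at least $\delta R$. Let $S\ge(R/\delta)^C$ and $U=RS^3$, and let the $G_i$ be $1$-bounded and supported on $[-U,U]$. If
\[\Bigl|\sum_{j\in\Z}\ \sum_{1\le s\le S}\ \prod_iG_i(j+P_i(s))\Bigr|\ge\delta US\,,\]
then $\|G_1\|_{k,M,U}\gg\delta^C$ for $M=\prod_{i>1}|e_1-e_i|$.
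\item For each $k$ there are $k'$ and $C$ with the following property. Let $G$ be $1$-bounded and supported on $[-U,U]$. Let $M,M'$ be independent copies of a random positive integer which always satisfies $(M/\delta)^C\le U$. Suppose $\EE\|G\|_{k,M,U}\ge\delta$, and that $\gcd(M,M')>R$ with probability at most $\delta^C$. Then $\|G\|_{k',1,U}\gg(\delta/R)^C$.
\end{enumerate}
\end{Theorem}

Part (1) is due to Leng \cite{Leng}, using \cite{LSS}; see \cite[Proposition 4.1]{MTW}. Parts (2) and (3) are special cases of two results of \cite{KKL}: the control of polynomial progressions by box norms, and the concatenation theorem for box norms. We have rewritten their conclusions using the monotonicity of box norms under passage to subprogressions. The uniformity in the coefficients in (2) can also be deduced from the case of fixed vector valued polynomials, by pulling back along the affine maps $\Z^{3r}\to\Z$ whose linear part is given by the nonconstant coefficients.

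For a $1$-bounded $G$ supported on $[1,50N]$, define its dual function by
\[\DD G(s)=(M/N)^k\sum_{h\in\Z^k}\prod_{\omega\ne0}\mathcal C^{|\omega|}G(s+M\omega\cdot h)\,.\]
The next lemma is a version of a known device for removing dual functions evaluated along polynomials \cite{Frantz}.

\begin{Lemma}\label{Dual}
Let $P\in\Z[s]$ have degree at most $2$, with $P(s)\ll N$ for $s\ll U$, and let $M\le U$. For any function $c$ supported on $[-U,U]$,
\[\sum_sc(s)\,\DD G(P(s))\ll_kU\,\|c\|_{2^k-1,M,U}\,.\]
\end{Lemma}

\begin{proof}
Replace $s$ by $s+M\sum_{\omega\ne0}u_\omega$ and average over $1\le u_\omega\le U/M$. Then $P(s)$ increases by $M$ times a sum of monomials in the $u_\omega$. Each monomial has size $O(N/M)$ and involves at most two variables $u_\omega,u_{\omega'}$. Choose a vector in $\Z^k$ whose inner product with both $\omega$ and $\omega'$ is $1$, and subtract the monomial times this vector from $h$. After these substitutions the factor of $\DD G$ indexed by $\omega$ does not depend on $u_\omega$. Applying Cauchy-Schwarz once in each $u_\omega$, and then H\"older's inequality in $s$, removes all these factors. What remains is the sum defining the stated norm of $c$, with Fej\'er weights. These are removed by Fourier expansion and the Gowers-Cauchy-Schwarz inequality.
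\end{proof}

\begin{Definition}
A function $F$ on $[1,50N]$, which may depend on the auxiliary system, is {\em negligible} if for every $A$
\[\EE\,\phi_1(\alpha)\phi_2(\beta)\phi_3(v)F(|v|)\ll_A\LL^{-A}\,,\]
uniformly over $1$-bounded functions $\phi_i$ depending on the system, with $\phi_3$ periodic modulo $mm'$.
\end{Definition}

\begin{Proposition}\label{Negligible}
Let $X\ge X_0$. Let $\fa$ run over the nonzero ideals of $\Z$, or over those of the ring of integers of $K_0$, and let
\[F(s)=\sum_{e\Nm\fa=s}g_e(\Nm\fa)\,c(\fa)\,.\]
Suppose each $g_e$ vanishes on $[1,X]$ and has total variation at most $(\tau(e)\LL)^{O(1)}$ on $[1,50N]$. Then $F$ is negligible in each of the following cases.
\begin{enumerate}
\item[(a)] The ring is $\Z$, and $c=\mu$ or $c=\mu\chi_0$.
\item[(b)] $c(\fa)=\psi(\fa)\sum_\fd c_\fd(1_{\fd\mid\fa}-1/\Nm\fd)$. Here $\psi=1$ or, over $K_0$, $\psi=\chi$. The sum is over rough $\fd$ with $\log\Nm\fd\ll\LL^{-0.01}\log X$, and $|c_\fd|\le(\tau(\Nm\fd)\LL)^{O(1)}$.
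\item[(c)] The field is $K_0$ and $c=\chi$.
\end{enumerate}
The $g_e$ and $c_\fd$ may depend on the auxiliary system. If $X\ge X_0^2$, the same holds with $c$ restricted to rough ideals.
\end{Proposition}

\begin{proof}
We have $|F(s)|\le(\tau(s)\LL)^{O(1)}$. Suppose the expectation in the definition exceeds $\LL^{-A}$ in absolute value. Put $T=\LL^{A'}$, with $A'$ large, and $G=T^{-1}F1_{|F|\le T}$. By (\ref{moments}), the expectation with $G$ in place of $F$ is at least $\delta=\LL^{-A}/2T$. Below, the exponents in $\delta^{O(1)}$ and the order $k$ are absolute.

{\em Step 1: removing $\phi_1$ and $\phi_2$.} In the coordinates $(a,x,b)$, the substitution $x\mapsto x+i$ fixes $\alpha$. The two substitutions
\[(a,x,b)\mapsto(a+j,\,x,\,b-jx),\qquad(a,x,b)\mapsto(a+j',\,x,\,b-j'(x+i))\]
commute. They fix the elements $\beta$ attached to $(a,x,b)$ and to $(a,x+i,b)$, respectively. Let $\eta$ be a large fixed power of $\delta$. Let each of $i,j,j'$ be the difference of two independent uniform multiples of $m_0$ in $[0,\eta L]$. The substitutions then preserve the congruence conditions, and change the law of the pair by $O(\eta)$. Three applications of Cauchy-Schwarz give
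\begin{equation}\label{cube}
\EE\,\Bigl|\EE_{a,b}\prod_{\omega\in\{0,1\}^3}\mathcal C^{|\omega|}\bigl(\phi_3(v_\omega)G(|v_\omega|)\bigr)\Bigr|\gg\delta^8\,.
\end{equation}
By (\ref{defv}), $v_\omega=\lambda_\omega b-a^3+R_\omega(a)$. Here $\lambda_\omega=\lambda+\omega_1i-\omega_2j-\omega_3j'$, and $R_\omega$ is an integer polynomial of degree at most $2$ whose coefficient of $a^\nu$ is $O(L^{3-\nu})$.

We discard a set of $(\lambda,i,j,j')$ of probability $o(\delta^8)$. We may then assume that the $\lambda_\omega$ differ pairwise by at least $\delta^{O(1)}L$, that $\lambda$ is prime to $mm'$, and that $\tau(\lambda)$ and the powerful part of $\lambda$ are at most $\delta^{-O(1)}$.

{\em Step 2: a Gowers norm.} Let $\lambda_*=\prod\lambda_\omega$. Write $a=a_0+m_0\lambda_*s$ and $b=b_0+m_0b'$, with $a_0$ and $b_0$ least residues. Then $v_\omega$ is a constant plus $m_0\lambda_\omega(b'+P_\omega(s))$. The polynomial $P_\omega\in\Z[s]$ is cubic with leading coefficient $e_\omega=-m_0^2\lambda_*^3/\lambda_\omega$, and its other coefficients are $O(|e_\omega|)$. Apply Theorem~\ref{Inputs}(2) to these eight polynomials and the zero polynomial, which carries the restriction on the size of $b$. The relevant length is $U\asymp N/m_0L$. We find that, on average, the restriction of $G$ to the class of $|v|$ modulo $m_0\lambda$ has Gowers norm at least $\delta^{O(1)}$ along multiples of
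\[M=m_0\lambda\,|e_0|\prod_{\omega\ne0}|e_0-e_\omega|\le L^{O(1)}\,.\]
The factor $\phi_3$ is constant on that class.

Modulo $\lambda$, and modulo each $q\in\cQ$, the number $v$ is a cubic in $a$ with leading coefficient $-1$. So the law of $v$ modulo $m_0\lambda$ is at most $3^{2n}\delta^{-O(1)}$ times the uniform law. For large $A'$ we have $3^{2n}\le1/\delta$, and therefore
\begin{equation}\label{normlarge}
\EE\,\|G\|_{k,M,N}^{2^k}\ge\delta^{O(1)}\,.
\end{equation}

The integer $M$ divides a fixed power of the product of $m_0$, the $\lambda_\omega$ and the nonzero integers $(\lambda_\omega-\lambda)/m_0$. Let $M'$ be an independent copy. With probability $1-O(Q^{-1/2})$, neither is divisible by an auxiliary prime belonging to the other. Each factor other than $m_0$ has size $O(L)$, and is divisible by a given $e$ prime to $mm'$ with probability $O(1/e+L^{-2/3})$. Summing the square of this bound over large $e$, we obtain an absolute $\gamma>0$ such that
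\begin{equation}\label{gcd}
\gcd(M,M')>R\quad\text{with probability }O(R^{-\gamma}+Q^{-1/2})\,.
\end{equation}

{\em Step 3: the convolution.} We have $\|G\|_{k,M,N}^{2^k}=N^{-1}\sum_sG(s)\DD G(s)$. Replacing the first $G$ by $F/T$ causes an error $O_r(\LL^{O_r(1)}T^{-r})$, for every $r$. Choosing first $r$ and then $A'$ large makes this small compared with (\ref{normlarge}). So $\EE|\sum_sF(s)\DD G(s)|\ge N\LL^{-O(1)}$. By partial summation, we will have a contradiction once we show that
\begin{equation}\label{goal}
\EE\ \sup\ \frac1{X'}\Bigl|\sum_{\Nm\fa\le X'}c(\fa)\,\DD G(e\Nm\fa)\Bigr|
\end{equation}
is smaller than every negative power of $\LL$. The supremum is over $e$ and $X'\ge X$ with $eX'\le50N$.

In case (a) apply Lemma~\ref{Dual} with $P(s)=es$, and expand the indicator of $[1,X']$ in a Fourier series. This bounds (\ref{goal}) by a multiple of $\LL\sum_U\EE\|c1_{[1,U]}\|_{2^k-1,M,U}$, where $U$ runs over the powers of $2$ between $X$ and $100N$. Now $c$ does not depend on the system, and $\chi_0$ is a fixed combination of additive characters. So the required bound follows from (\ref{gcd}) and Theorem~\ref{Inputs}(1) and (3).

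In case (b) we treat $K_0$; the case of $\Z$ is the same with a linear polynomial. Up to a finite group of units, the ideals in a given class correspond to the nonzero points $(s,s')$ of a lattice, and the norm is a positive definite quadratic form. Apply Lemma~\ref{Dual} in $s$, with $U\asymp\sqrt{X'}$. By H\"older's inequality it suffices to bound the mean over $s'$ of $\|c(\cdot,s')\|_{l,M,U}^{2^l}$, where $l=2^k-1$ and $c$ is cut off at norm $X'$.

Expand this as a sum over tuples $(\fd_\omega)$ indexed by $\{0,1\}^l$. For each tuple we average a function of period $U^{o(1)}$ over the lattice points of a convex body. There are $U^{o(1)}$ tuples and $M=U^{o(1)}$. So we may replace each function by its mean over a period, with total error $O(U^{-1/2})$. By the Chinese remainder theorem this mean is zero unless some prime $p>z_0$ divides two of the $\Nm\fd_\omega$. Such a $p$ does not divide $M$, since $M<z_0$. Hence it divides the norms at two given vertices of the cube with probability $O(p^{-2})$. Estimate the remaining terms in absolute value by Euler products. The prime $p$ contributes $O(p^{-2})$, and every other prime $r$ contributes $1+O(1/r)$. The total is at most $\LL^{O(1)}/z_0$, which suffices.

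{\em Step 4: the remaining assertions.} Case (c) follows from (b) by an argument of Tur\'an-Kubilius type. Let $\zeta$ be a primitive cube root of unity. Let $c^\pm$ be the function in (b) with $\psi=\chi$, and with $c_\fd$ the indicator of the primes $\fp$ of degree one satisfying $\chi(\fp)=\zeta^{\pm1}$ and $z_0<\Nm\fp\le z_0^2$. Conjugation exchanges these two sets of primes. So they have the same norms, and the same sum $\varrho=\sum1/\Nm\fp\gg1$. It follows that $\zeta^{-1}c^+-\zeta c^-$ and $\varrho(\zeta-\zeta^{-1})\chi$ have the same sum over the ideals of any given norm.

Finally, in each case the restriction of $c$ to rough ideals is the convolution of $c$ with a $1$-bounded function supported on smooth ideals. The terms in which the smooth ideal has norm at most $X_0$ give a function of the kind already treated. The other terms vanish unless $v$ has a smooth divisor in $(X_0,X_0z_0]$. By Rankin's method this has probability at most $m_0L\LL^{O(1)}\exp(-\LL^{0.05})$. So those terms are negligible, by (\ref{moments}) and Cauchy-Schwarz.
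\end{proof}

\section{Inert Primes}\label{Inert}

\subsection{Fixing the residual group}
Define the {\em colour} of a clean $\alpha$ to consist of the following data:
\begin{itemize}
\item the square classes of $\Nm(\alpha)$ at the primes of $\cQ$;
\item the group of classes in $H(\Sigma\cup\cQ)$ which are trivial at every prime greater than $z$ dividing $\Nm(\alpha)$ to odd order;
\item the dimension of $X(\alpha)$, its image in $\bigoplus_{q\in\cQ}H_q/V_q$, and whether $\sigma(\alpha)$ is zero in $X(\alpha)$.
\end{itemize}
Define the colour of $\beta$ in the same way. The colour of $v$, when it is prime to $mm'$, is the list of its Legendre symbols at $\cQ$. The subspaces above have bounded dimension or codimension in spaces of dimension $O(n)$, so there are $\LL^{O(1)}$ colours.

The three colours determine $J$, the group $B$, and whether the pair is nondegenerate. By Proposition~\ref{Many} we can choose for each system a set $\mathcal E$, either empty or consisting of all pairs with one nondegenerate triple of colours, such that
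\begin{equation}\label{mass}
\EE\,1_{\mathcal E}1_{w\text{ rough}}\ge\LL^{-O(1)}\,.
\end{equation}
The indicator of $\mathcal E$ has the form $\phi_1(\alpha)\phi_2(\beta)\phi_3(v)$. Let $B$ be the common residual group, or $0$ if $\mathcal E$ is empty.

Choose $j\in\{\dim B,1+\dim B\}$ with $(-1)^j=\chi_0(w)$. Let $\mathcal T$ be the set of products $t$ of $j$ distinct mixed primes in $(z_0,z_1]$ such that no nonzero element of $B$ is trivial at all of them. Every such $t$ is rough and at most $D$. Put $\vartheta=\sum_{t\in\mathcal T}1/t$.

\begin{Lemma}
We have $\vartheta\ge\LL^{-O(1)}$.
\end{Lemma}

\begin{proof}
A nonzero class in $B$ cuts out an $S_4$-extension of $\Q$ with discriminant at most $Q^{O(n)}$. The primes whose Frobenius is a $4$-cycle are mixed, and the class is nontrivial at them. By Stark \cite{Stark}, an exceptional zero of the zeta function of this field would come from its only quadratic subfield, the fixed field $K_0$. So the effective Chebotarev theorem \cite{LO} shows that the reciprocals of these primes in $(z_0,z_1]$ sum to $\gg\log\LL$. Choose the primes of $t$ one at a time. As long as some nonzero class is trivial at all the previous primes, require it to be nontrivial at the next. This gives $\vartheta\ge(c'\log\LL)^j/j!$ for a constant $c'>0$, and $j\ll\log\LL$.
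\end{proof}

\subsection{Selberg's identity}
For an arithmetic function $G$ put
\[\Phi(G)=\EE\ 1_{\mathcal E}\,1_{w\text{ rough}}\ \vartheta^{-1}\sum_{t\in\mathcal T,\ t\mid w}G(w/t)\,.\]
If $G$ is a function on the ideals of $K_0$, we apply $\Phi$ to $s\mapsto\sum_{\Nm\fa=s}G(\fa)$. We must show that $\Phi$ gives positive weight to the inert primes. Gowers uniformity of Chebotarev primes is known in qualitative form \cite{FKT}, but (\ref{mass}) requires a saving of a power of $\LL$. We get by with uniformity of $\mu$, by arguing as in Bombieri's asymptotic sieve \cite[Chapter 3]{FI}.

Let $\Lambda$ be the von Mangoldt function on $\Z$. On the ideals of $K_0$ put $\Lambda_i=\mu*\log^i\Nm$ for $i=1,2$. These functions are nonnegative, and $\Lambda_i(\fp)=\log^i\Nm\fp$. Let $\Phi_0$ be the value of $\Phi$ on the constant function $1$ on the ideals of $K_0$.

For either $\Q$ or $K_0$, and for every $A$, the prime ideal theorem gives
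\begin{equation}\label{mobius}
\sum_{\substack{\fd\text{ rough}\\\Nm\fd\le D}}\frac{\mu(\fd)}{\Nm\fd}\ll\LL^{-A},\qquad
-\sum_{\substack{\fd\text{ rough}\\\Nm\fd\le D}}\frac{\mu(\fd)\log\Nm\fd}{\Nm\fd}=\kappa+O(\LL^{-A})\,.
\end{equation}
Here $\kappa\gg1$ is the product of $(1-1/\Nm\fp)^{-1}$ over the smooth primes, divided by the residue of the zeta function. To see this, write the restriction of $\mu$ to rough ideals as $\mu*1_{\text{smooth}}$, and discard the smooth ideals of norm greater than $\sqrt D$. From now on $\kappa$ denotes the constant for $K_0$.

\begin{Lemma}\label{Selberg}
Up to errors $O_A(\LL^{-A})$ we have
\begin{gather*}
\Phi(\Lambda)\gg\EE\,1_{\mathcal E}1_{w\text{\rm\ rough}},\qquad\Phi(\Lambda_1)=(1+o(1))\kappa\Phi_0,\\
\Phi(\Lambda_2)=(2+o(1))\kappa\LL\Phi_0,\qquad\Phi(\chi\Lambda_2)\ll\LL^{0.3}\Phi_0\,.
\end{gather*}
\end{Lemma}

\begin{proof}
Only rough ideals $\fa$ with $\log\Nm\fa=(1+o(1))\LL$ contribute. Write
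\[\Lambda_i(\fa)=\sum_{\fd\mid\fa}\mu(\fd)\log^i(\Nm\fa/\Nm\fd)\,.\]
Summing the M\"obius function of $K_0$ over ideals of given norm yields $\mu*\mu\chi_0$. If $\Nm\fd>D$, one of the two variables in this convolution exceeds $\sqrt D$. So these terms are negligible by Proposition~\ref{Negligible}(a), with $v_0$, $t$ and the remaining variables absorbed in $e$. In the terms with $\Nm\fd\le D$, part (b) lets us replace $1_{\fd\mid\fa}$ by $1/\Nm\fd$. By (\ref{mobius}) the sum then becomes $\kappa+o(1)$ for $i=1$, and $2\kappa\log\Nm\fa+O(\log^3D)$ for $i=2$. This proves the second and third estimates.

The first is proved in the same way over $\Z$. There we use (b) to replace the condition that $t$ times the M\"obius variable divides $w$ by its density. The sum over $t$ then cancels $\vartheta^{-1}$.

For the last estimate write
\[\chi(\fa)\Lambda_2(\fa)=\sum_{\fd\fb=\fa}\mu(\fd)\chi(\fd)\,\chi(\fb)\log^2\Nm\fb\,.\]
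The terms with $\Nm\fb>D$ are negligible by (c). The others are bounded by $\log^2D$ times the number of rough $\fb\mid\fa$ with $\Nm\fb\le D$. By (b), the value of $\Phi$ on this number is $O(\Phi_0\log D)$, up to a negligible error.
\end{proof}

\begin{proof}[Proof of Theorem \ref{RankOne}]
Every $w/t$ occurring in $\Phi$ has $\chi_0(w/t)=1$, by the choice of $j$. Proper prime powers contribute $O(N^{-1/3})$ to $\Phi(\Lambda)$ and $\Phi(\Lambda_1)$, because $v$ takes each value with probability at most $N^{-1+o(1)}$. So $\Phi(\Lambda_1)=2\Phi(\Lambda)+O(N^{-1/3})$. By (\ref{mass}) and Lemma~\ref{Selberg} it follows that $\kappa\Phi_0\ge\LL^{-O(1)}$.

The indicator of $\chi(\fa)=1$ is $(1+\chi+\bar\chi)/3$. So the ideals with $\chi(\fa)=1$ contribute $(2/3+o(1))\kappa\LL\Phi_0$ to $\Phi(\Lambda_2)$. Since $\Lambda_2\ge0$, the prime ideals among them contribute at most $(2/3+o(1))\kappa\Phi_0$ to $\Phi(\Lambda_1)$. Hence the primes of degree one with $\chi(\fp)\ne1$ contribute at least $(1/3-o(1))\kappa\Phi_0$. Their norms are inert in $K$. By (\ref{coprime}), the pairs with $\Pi(\alpha)\cap\Pi(\beta)\ne\emptyset$ contribute $O(z^{-1/2})$.

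For every large $N$ there is therefore a pair satisfying the hypotheses of Proposition~\ref{Descent}, with $p>N^{1/2}$. So $\dim\Sel^{(2)}(E^d)\le2$. The inert prime $p$ does not divide $\Nm(\alpha)\Nm(\beta)$, so $\ord_pd=1$. Thus we obtain infinitely many square classes $d$. Also $E^d(\Q)$ is torsion free for large $p$, because $f$ is irreducible and inertia at $p$ acts as $-1$ on torsion of order prime to $p$. Hence $P$ has infinite order.

Assertions (1) and (2) now follow from Lemma~\ref{Wclass}. By (1) the root number of $E^d$ is $-1$. By Monsky's theorem \cite{Monsky} and the Cassels pairing, $\dim\Sel^{(2)}(E^d)$ is odd. It is therefore $1$.
\end{proof}

\section{The Isogeny Descent}\label{Isog}

\begin{table}[ht]
\caption{Curves with a rational $\ell$-isogeny}\label{jtable}
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{|rl|rl|}\hline
$\ell$ & $j$ & $\ell$ & $j$\\\hline
11 & $-32^3$ & 43 & $-960^3$\\
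17 & $-17^2\cdot101^3/2$ & 67 & $-5280^3$\\
19 & $-96^3$ & 163 & $-640320^3$\\
37 & $-7\cdot11^3$ & & \\\hline
\end{tabular}
\end{table}

\begin{proof}[Proof of Theorem \ref{Main}]
Take an isogeny $\varphi:E\to E'$ of degree $\ell$ with $j(E)$ as in Table~\ref{jtable}, and let $\varphi'$ be its dual. There is no rational cyclic isogeny of degree $2\ell$ \cite{Kenku,Mazur}, so $E(\Q)[2]=0$. The discriminant of $E$ is negative because $j(E)<1728$. Since $E[2]\simeq E'[2]$, both curves have equations of the kind in Theorem~\ref{RankOne}. Let $\Sigma_0$ consist of $\infty$, $2$, $\ell$ and the primes dividing the discriminants of these equations. We only consider $d$ divisible to odd order by a large prime, so that $E^d(\Q)$ and $E'^d(\Q)$ are torsion free. Put
\[\delta(d)=\dim\Sel^{(\varphi)}(E^d)-\dim\Sel^{(\varphi')}(E'^d)\,,\]
where $\Sel^{(\varphi)}(E^d)\subset\mathrm H^1(\Q,E^d[\varphi])$. Cassels' formula \cite{CasselsVIII} reads
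\[\ell^{\delta(d)}=\prod_r\frac{\#\bigl(E'^d(\Q_r)/\varphi E^d(\Q_r)\bigr)}{\#E^d(\Q_r)[\varphi]}\,.\]
For $r\notin\Sigma_0$ the factor is a power of $\ell$ and also a ratio of Tamagawa numbers dividing $4$, so it is $1$. Thus $\delta(d)$ depends only on the square classes of $d$ at $\Sigma_0$. The factor at $\infty$ is $1$ for one sign of $d$ and $1/\ell$ for the other. So there is a $d_0$ with $\delta(d_0)$ odd. Exchanging $E$ and $E'$ if necessary, we may assume $\delta(d_0)\ge1$.

The exact sequence relating the $\varphi$-, $\varphi'$- and $\ell$-Selmer groups \cite[Lemma 6.1]{SS} ends in a group of square order; see \cite[Section 2]{CM}. Hence $\Sel^{(\ell)}(E^{d_0})$ has odd dimension. By the $\ell$-parity theorem \cite{DD}, the root number of $E^{d_0}$ is $-1$.

Choose a prime $p_0\notin\Sigma_0$ which splits completely in $\Q(E'[\varphi'])$. The groups $E'(\F_{p_0})$ and $E(\F_{p_0})$ have the same order and $\varphi'$ is not injective on the first, so it is not surjective. Choose a point outside its image. This point does not have order $2$, so its $X$-coordinate lifts to an integer $x_0$ with $p_0\nmid f(x_0)$.

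Let $d$ and the point $P\in E^d(\Q)$ be as in Theorem~\ref{RankOne}. Then $E^d$ has rank one and $\delta(d)=\delta(d_0)$. Over $\Q_{p_0}$ the twist is trivial, and $P$ reduces to the chosen point or its negative. So $P\notin\varphi'E'^d(\Q)$. This gives $\dim\Sel^{(\varphi')}(E'^d)\ge1$, and hence $\dim\Sel^{(\varphi)}(E^d)\ge2$. On the other hand, both Mordell-Weil groups are infinite cyclic, so
\[[E^d(\Q):\varphi'E'^d(\Q)]\cdot[E'^d(\Q):\varphi E^d(\Q)]=\ell\,.\]
The first index is $\ell$, so the second is $1$. Therefore $\Sha(E^d)[\varphi]\simeq\Sel^{(\varphi)}(E^d)$, and this contains $(\Z/\ell\Z)^2$.
\end{proof}

\end{document}
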